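\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{assumption}[proposition]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\dA}{\mathbb A}\newcommand{\dC}{\mathbb C}\newcommand{\dH}{\mathbb H}
\newcommand{\dP}{\mathbb P}\newcommand{\dQ}{\mathbb Q}\newcommand{\dT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
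\newcommand{\cQ}{\mathcal Q}\newcommand{\sS}{\mathscr S}\newcommand{\bH}{\mathbf H}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\fE}{\mathfrak E}
\newcommand{\rH}{\mathrm H}\newcommand{\rU}{\mathrm U}\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Ig}{\mathrm{Ig}}\newcommand{\Jac}{\mathrm{Jac}}\newcommand{\iso}{\mathrm{iso}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}\newcommand{\ol}{\overline}\newcommand{\hs}{\mathsf s}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\supp}{supp}

\title[Tempered Representations and AIPF]{Tempered representations of unitary groups and the arithmetic inner product formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

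\begin{document}
\begin{abstract}
We prove Liu's arithmetic inner product formula for every tempered holomorphic cuspidal representation of $\rU(r,r)$ of weight $2r$ and root number $-1$, over every CM extension $E/F$, including $F=\dQ$. No condition is placed on the ramification of the extension or of the representation, and the local components need not be generic. Hence a simple central zero of the $L$-function always produces a nonzero class in the Chow group of a unitary Shimura variety. We treat the bad places through the Hodge--Tate period map, without any Kudla--Rapoport formula at those places.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The Gross--Zagier formula \cite{GZ} expresses the height of a Heegner point as a central derivative of an $L$-function. Kudla \cite{Kud97} proposed to view such formulas as arithmetic forms of the theta correspondence. For the groups $\rU(r,r)$, Liu made this precise in the \emph{arithmetic inner product formula} \cite[Conjecture 3.11]{Liu1}, and he proved the case $r=1$ in \cite{Liu2}.

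For $r>1$, progress has followed that on the Kudla--Rapoport conjecture.
\begin{itemize}
\item Using the theorem of Li and Zhang \cite{LZ}, Li and Liu \cite{LL1} treated everywhere unramified CM extensions, with unramified or almost unramified components at inert places.
\item In \cite{LL2} they added spherical components at ramified places and general components at split places.
\item Using the work of He, Li, Shi and Yang on Kr\"amer models \cite{HLSY}, Chi \cite{Chi} added regularly almost spherical components at ramified places.
\end{itemize}
The modularity of the generating series, which is needed to define the arithmetic theta lifting, is now a theorem of Raum \cite{Raum}.

In these works each bad nonsplit place requires a regular integral model and an exact intersection formula on it. So only a few types of Iwahori-spherical representations can occur at nonsplit places. They also assume that the $2$-adic places split, that $F\neq\dQ$, and a condition on reflex fields. We remove all of these restrictions.

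\subsection{Main results}
Let $E/F$ be any CM extension. Let $n=2r$, let $W$ be the split skew-hermitian space of rank $n$ over $E$, and put $G=\rU(W)$ and $\dA=\dA_F$.

\begin{assumption}\label{asp}
$\pi$ is a cuspidal automorphic representation of $G(\dA)$ with doubling root number $-1$ such that
\begin{enumerate}
\item for $v\mid\infty$, $\pi_v$ is the holomorphic discrete series with Harish-Chandra parameter $\{\frac{n-1}2,\dots,\frac{1-n}2\}$;
\item for $v\nmid\infty$, $\pi_v$ is tempered.
\end{enumerate}
\end{assumption}

Theta dichotomy attaches to $\pi$ a totally positive definite incoherent hermitian space $V$ of rank $n$ over $\dA_E$. Put $H=\rU(V)$, and let $\sigma$ be the theta lifting of $\pi^\infty$ to $H(\dA^\infty)$. Fix $E\subset\dC$, and let $X_L$ be the Shimura varieties of $V$, of dimension $n-1$ over $E$. Let $\ol X_L$ be the canonical toroidal compactification, which equals $X_L$ if $F\ne\dQ$. We write $\CH^r(\ol X_L)^0$ for the group of homologically trivial classes.

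\begin{theorem}\label{thm:main}
Let $\pi$ satisfy Assumption \ref{asp}. If $L'(\frac12,\pi)\neq0$, then
\[
\Hom_{H(\dA^\infty)}\Big(\sigma,\varinjlim_L\CH^r(\ol X_L)^0_\dC\Big)\neq0 .
\]
In particular, the localization of $\CH^r(\ol X_L)^0_\dC$ at the Hecke eigensystem of $\pi$ is nonzero whenever $\sigma^L\neq0$.
\end{theorem}

The classes are the arithmetic theta liftings $\Theta_\phi(f)$, recalled in Section \ref{ss:global}.

\begin{theorem}\label{thm:aipf}
Let $\pi$ satisfy Assumption \ref{asp}. For $i=1,2$, let $\phi_i=\otimes\phi_{iv}\in\sS(V^r(\dA^\infty))$ and $f_i=\otimes f_{iv}\in\pi$, where for $v\mid\infty$ the vectors $f_{iv}$ have lowest weight and $\langle\ol f_{1v},f_{2v}\rangle=1$. Then
\begin{equation}\label{eq:aipf}
\langle\Theta_{\phi_1}(f_1),\Theta_{\phi_2}(f_2)\rangle^\natural
=\frac{L'(\frac12,\pi)}{b_{2r}(0)}\,C_r^{[F:\dQ]}\prod_{v\nmid\infty}\mathfrak Z^\natural_{\pi_v,V_v}(\ol f_{1v},f_{2v},\phi_{1v}\otimes\ol\phi_{2v}).
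\end{equation}
\end{theorem}

The normalizations are those of \cite{LL1,Chi}. Thus $b_{2r}(s)=\prod_{i=1}^{2r}L(2s+i,\eta_{E/F}^{i})$, $C_r$ is the archimedean doubling zeta integral, and $\mathfrak Z^\natural$ is the normalized local one. The left side is Beilinson's height, normalized by the volume of the level. It is formed with an auxiliary prime $\ell$ outside a finite set depending on the data, and \eqref{eq:aipf} shows that it does not depend on $\ell$.

\begin{remark}
These theorems contain the two main theorems of \cite{Chi}. They apply to non-generic $\pi_v$, including those that are theta lifts from smaller groups. We do not use \cite[Hypothesis 6.6]{LL1}. Like the earlier works, we use the endoscopic classification \cite{Mok}, and so inherit its dependence on the twisted weighted fundamental lemma. We also use \cite{Raum} and the theory of Igusa stacks \cite{DHKZ1,DHKZ2,Kim}.
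\end{remark}

\subsection{Structure of this paper}
The global framework, and the comparison at good and archimedean places, are those of Li and Liu. The idea of disposing of bad places by special test functions and by the theta dichotomy for a nearby space is due to Yuan, Zhang and Zhang \cite{YZZ}, and was used in \cite{Liu2}. There are two obstacles in higher rank.
\begin{enumerate}
\item Special cycles meet the non-basic locus, which the nearby space does not describe.
\item The test functions that separate the cycles at a bad place are not the ones that kill the non-basic contribution.
\end{enumerate}
We overcome them in three stages.

\smallskip\noindent\textbf{(I) Representation theory (Section \ref{s:rep}).} We define a boundary sheaf $\cQ_T$ on $p$-adic projective space. We show that test functions coming from the open doubling orbit vanish in its equivariant homology.

\smallskip\noindent\textbf{(II) Geometry (Section \ref{s:geo}).} We bound the exponents in the cohomology of the Newton strata.

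\smallskip\noindent\textbf{(III) Local indices and the formula (Sections \ref{s:index} and \ref{s:aipf}).} We extend the local index from separated cycles to all pairs of cycles, in such a way that it factors through $\cQ_T$. This extension need not be a local height. But it has modular Fourier--Jacobi coefficients, and this carries the global identity from the first kind of test function to the second.

\smallskip The additional arguments needed at the cusps when $F=\dQ$ are in Appendix \ref{s:cusp}.

\section{Notations}

\subsection{Notations for Local Theory}
Let $v\mid p$ be a place of $F$ and $V$ a hermitian space of rank $m$ over $E_v$. Let $\tau\colon E_v\to K$ be an $F_v$-algebra map onto a field, and view $V_\tau=V\otimes_{E_v,\tau}K$ as a submodule of $V$.
\begin{enumerate}[(L1)]
\item $Y$ is the Berkovich space of lines in $V_\tau$. A nonzero subspace $A\subset V_\tau$ gives a contractible compact subset $\dP(A)\subset Y$ \cite{Ber90}. For a submodule $A\subset V$ put $\dP(A)=\dP(A_\tau)$.
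\item For $z\in Y$, $J(z)$ is the smallest subspace $J\subset V_\tau$ with $z\in\dP(J)$. Put $\Omega_J=\{z: J(z)=J\}$. Let $Y_k$ be the set where $J(z)$ is totally isotropic of dimension $k$. The sets $Y_1\cup\dots\cup Y_k$ are closed, and $Y^\iso$ denotes their union. If $v$ splits, then $Y^\iso=Y$.
\item For $J$ totally isotropic of dimension $k$, put $V_J=J^\perp/J$. The stabilizer of $J$ is $P_J=M_JN_J$, with $M_J=\GL(J)\times\rU(V_J)$ and modulus $\delta_J=|\det_J|^{m-k}$. Let $a_J\in\GL(J)$ be the scalar $p$, and put $q=|p|_K^{-1}$.
\item Let $\bH$ be a product of $\rU(V)$ with other reductive groups over non-archimedean local fields, the latter acting trivially on $Y$. We use the bounded derived category of smooth $\bH$-equivariant sheaves of complex vector spaces on the topological space $Y$; see \cite{Schn}. For an invariant locally closed subset $Y'$ put
\[
\dH(Y',\cG)=\RG_c(Y',\cG)\otimes^{\mathrm L}_{\bH}\dC,\qquad \dH(\cG)=\dH(Y,\cG),
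\]
with cohomology groups $\dH^i$. Compact induction, unnormalized, is written $\ind$.
\end{enumerate}
Since $Y_k=\rU(V)\times^{P_J}\Omega_J$, Shapiro's lemma identifies $\dH(Y_k,\cG)$ with the derived coinvariants of
\begin{equation}\label{eq:shapiro}
\RG_c(\Omega_J,\cG)_{N_J}\otimes\delta_J^{-1}
\end{equation}
under $M_J$ and the other factors of $\bH$. The element $a_J$ is central in $M_J$. So if it acts locally finitely on the cohomology of \eqref{eq:shapiro}, only its generalized eigenspace for the eigenvalue $1$ contributes.

\subsection{Notations for Global Theory}\label{ss:global}
Let $\pi$ and $V$ be as in the introduction.
\begin{enumerate}[(G1)]
\item $S$ is the set of places of $F$ above a finite set of at least two primes, containing $2$ and the primes ramified in $E$. Outside $S$, we require that $\pi$ be unramified, that $V$ have a self-dual lattice $\Lambda$, and that the vectors in Theorem \ref{thm:aipf} be the standard spherical ones. Let $L^S$ be the stabilizer of $\Lambda$. Unless otherwise stated, levels are neat and of the form $L_SL^S$.
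\item $\ell$ is a prime not below $S$. Fix an isomorphism $\ol\dQ_\ell\simeq\dC$. Let $O$ be the ring of integers of a finite extension of $\dQ_\ell$ containing the Hecke eigenvalues of $\pi$.
\item $\omega$ is the Weil representation in the Schr\"odinger model, and $T(x)$ is the moment matrix of a tuple $x$. Put $V^j_T=\{x\in V^j:T(x)=T\}$. Let $\sS^S$ be the $G(\dA^{\infty,S})$-span of $1_{\Lambda^r}$, and put $\sS=\sS(V_S^r)\otimes\sS^S$. A function in $\sS(V_v^{2r})$ is \emph{regular} if it is supported on bases of $V_v$.
\item $\dT$ is the complex spherical Hecke algebra of $H$ at the split places outside $S$ and prime to $\ell$. Let $\fm\subset\dT$ be the maximal ideal given by $\sigma$. On $1_{\Lambda^r}$, every element of $\dT$ acts as the corresponding Hecke operator of $G$. If $\fa\subset\fm$ is an ideal of finite codimension, a \emph{projector modulo $\fa$} is a lift to $\dT$ of the idempotent of $\dT/\fa$ at $\fm$.
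\item Fix one of these split places $w$, of degree one over $\dQ$. In terms of the Satake parameters at $w$, put $\hs=\prod_{i\neq j}(\alpha_i/\alpha_j-q_w)\in\dT$. Temperedness gives $\hs\notin\fm$.
\item $\Herm_j^+$ is the set of totally positive definite hermitian matrices of size $j$ over $E$. For $T\in\Herm_j^+$ and $x\in V^j_T$, the space $x^\perp$ is incoherent; put $H_x=\rU(x^\perp)$. For $j=r$, the special cycle $Z_T(\phi)$ on $X_L$ is the sum over $h\in H_x(\dA^\infty)\backslash H(\dA^\infty)/L$ of the images of the Shimura varieties of $x^\perp$ of level $H_x\cap hLh^{-1}$, weighted by $\phi(h^{-1}x)$. On $\ol X_L$ we take its closure.
\item Let $\mathbf q^T(g_\infty)$ be the value, at a tuple with moment matrix $T$, of $\omega(g_\infty)$ applied to the Gaussian. By \cite[Theorem A]{Raum}, Kudla's series
\[
Z_\phi(g)=\sum_{T\geq0}Z_T(\omega(g^\infty)\phi)\,\mathbf q^T(g_\infty)
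\]
is a finite sum of holomorphic automorphic forms times elements of $\CH^r(X_L)_\dC$. So it has an $\fm$-primary component $Z^\fm_\phi$. By Lemma \ref{le:boundary}, $\fm$-primary classes lift uniquely to $\fm$-primary classes on $\ol X_L$. Put $\Theta_\phi(f)=\int_{G(F)\backslash G(\dA)}\ol{f(g)}Z_\phi^\fm(g)\,dg$.
\item We use Beilinson's pairing \cite{Bei} as in \cite{LL1}. It is defined on classes that vanish in $\rH^{2r}(\ol X_{L,E_u},\dQ_\ell(r))$ for all finite $u\nmid\ell$. For disjoint cycles it is the sum of archimedean terms and of the terms $\log q_u\,\langle Z_1,Z_2\rangle_u$. For $u\nmid\ell$, take a class of degree $2r-1$ on the complement of $Z_1$ whose coboundary is the class of $Z_1$. Up to a universal sign, $\langle Z_1,Z_2\rangle_u$ is its trace over $Z_2$, in $\rH^1(E_u,\dQ_\ell(1))=\dQ_\ell$. The pairing is extended sesquilinearly, and $\langle\,,\rangle^\natural=\vol^\natural(L)\langle\,,\rangle$ with the volume of \cite[Definition 3.8]{LL1}.
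\end{enumerate}
Heights lie a priori in $\dC\otimes_\dQ\dQ_\ell$. An element of this ring vanishes if it does so under every choice of isomorphism in (G2). We therefore treat heights as complex numbers.

\section{Doubling Zeta Integrals and the Boundary Sheaf}\label{s:rep}

\subsection{Recollections on the Doubling Method}
At a finite place, let $I_j(s)$ be the degenerate principal series of $\rU(j,j)$, with the appropriate splitting character. Let $R_j(V')$ be the space of $\rU(V')$-coinvariants of $\sS(V'^j)$. We use the following facts.
\begin{enumerate}[(D1)]
\item The Siegel--Weil map $\Phi\mapsto f_\Phi$ embeds $R_j(V')$ in $I_j(\frac12(\operatorname{rank}V'-j))$. The representation $I_j(0)$ is the direct sum of the $R_j(V')$ with $V'$ of rank $j$, and these are irreducible. If $E_v$ is a field and $V'$ has rank $j-1\geq1$, then $R_j(V')$ is irreducible and is not a quotient of $I_j(-\frac12)$. See \cite{KS}.
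\item For tempered $\pi_v$, the doubling zeta integral converges at $s=0$. It vanishes on $R_{2r}(V')$ for $V'\not\simeq V_v$ of rank $n$, and it spans $\Hom_{G\times G}(R_{2r}(V_v),\pi_v\boxtimes\pi_v^\vee)$. The full theta lift $\sigma_v$ is irreducible. See \cite[Theorem 4.1]{GI} and \cite[\S3]{LL1}; only temperedness is used there.
\end{enumerate}

Let $\cM$ be the space of holomorphic automorphic forms on $G(\dA)$ of the same weight as $\pi$. Let $\cM_\pi$ be the subspace of generalized eigenforms having the Hecke eigenvalues of $\pi$ at almost all split places.

\begin{lemma}\label{le:period}
\begin{enumerate}
\item $\cM_\pi$ consists of cusp forms. Every constituent $\pi'$ is tempered and has $L(\frac12,\pi')=0$.
\item Let $V'$ be a totally positive definite hermitian space of rank $n$ over $E$, and let $y\in V'^r$ be linearly independent. Let $\varphi$ be a smooth function on $\rU(V')(F)\backslash\rU(V')(\dA^\infty)$ with the Hecke eigenvalues $\fm$ at almost all split places. Then the period of $\varphi$ over $\rU(y^\perp)$ is zero.
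\end{enumerate}
\end{lemma}
\begin{proof}
(1) A non-cuspidal holomorphic form has a nonzero constant term along the stabilizer of an isotropic line. Its normalized exponent on $\GL_1$ is $r-\frac{n-1}2=\frac12$, so its Satake parameters are not tempered. By \cite{Mok}, $\pi$ has a generic parameter $\Pi$. The Galois representations attached to $\pi$ and $\pi'$ agree by Chebotarev's theorem, so $\pi'$ has parameter $\Pi$ too. Hence $\pi'$ is tempered. Its $L$-function agrees with that of $\pi$, up to Euler factors that are finite and nonzero at $\frac12$.

(2) Suppose not. For a suitable Schwartz function, Gaussian at infinity, the theta lift of $\varphi$ has nonzero $T(y)$-th Fourier coefficient. After conjugating $\varphi$ if necessary, this lift lies in $\cM_\pi$. So some $\pi'$ has a nonzero theta lift to $\rU(V')$. This contradicts (1) and the Rallis inner product formula.
\end{proof}

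\begin{lemma}\label{le:hecke}
Let $x\in V_w^{r-1}$ have nonsingular moment matrix, and let $\chi$ be a character of $H_x(F_w)$. Then $\hs$ is nilpotent on the spherical vectors of $\ind_{H_x(F_w)}^{H(F_w)}\chi$.
\end{lemma}
\begin{proof}
This representation is a twist of a quotient of $\sS(V_w^{r-1})$. A partial Fourier transform identifies the latter with a twist of the Schwartz space of $n\times(n-2)$ matrices. The piece of rank $j\le n-2$ is parabolically induced from a representation of $\GL_j\times\GL_{n-j}$ on which $\GL_{n-j}$ acts by a character. So two of its Satake parameters have ratio $q_w$.
\end{proof}

\subsection{The Boundary Sheaf}
In the rest of this section we work at a finite place $v$, which we drop from the notation. The space $V$ has rank $n$, and $\omega=\sS(V^r)$. Let $T$ be a nonsingular hermitian matrix of size $r$, and put $\sS_T=C_c^\infty(V^r_T)$.

Let $\cP_T$ be the direct image with compact supports on $Y$ of the constant sheaf on $\{(y,z)\in V^r_T\times Y:z\in\dP(y^\perp)\}$. It is a quotient of the constant sheaf $\sS_T$. Its stalk at $z$ is $C_c^\infty((J(z)^\perp)^r_T)$, and $\RG(Y,\cP_T)=\sS_T$.

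For totally isotropic $J$ define the Radon transform
\[
\mathrm R_J\colon\sS_T\to C_c^\infty((V_J)^r_T),\qquad \mathrm R_J\phi(y)=\int_{J^r}\phi(y+e)\,de\qquad(y\in(J^\perp)^r).
\]
The group $\GL(J)$ acts on the target by $|\det|^r$. As $T$ is nonsingular, $N_J$ is transitive on $y+J^r$. So the target is the space of $N_J$-coinvariants of the stalk of $\cP_T$ along $\Omega_J$.

For fixed $\phi$, the set of $J$ of a given dimension with $\mathrm R_J\phi\ne0$ is stable under an open subgroup, hence compact. Also $\mathrm R_J$ factors through $\mathrm R_{J'}$ for $J'\subset J$. So $\{z\in Y^\iso:\mathrm R_{J(z)}\phi\ne0\}$ is closed, and the following definition makes sense.

\begin{definition}
$\cQ_T$ is the quotient of $\cP_T$, supported on $Y^\iso$, whose stalk at $z\in Y^\iso$ is $C_c^\infty((V_{J(z)})^r_T)$.
\end{definition}

\begin{lemma}\label{le:exp}
\begin{enumerate}
\item If $N_J$ acts trivially on $\rH^*_c(\Omega_J,\cG)$ for all totally isotropic $J$, then $\dH(Y^\iso,\cG\otimes\cP_T)\simeq\dH(\cG\otimes\cQ_T)$.
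\item Let $x\in V^j$ have nonsingular moment matrix, and let $\cG$ be compactly induced from an $H_x$-equivariant complex $\cG'$ on $\dP(x^\perp)$. Let $J\subset x^\perp$ be totally isotropic of dimension $k$. Then the generalized $\alpha$-eigenspace of $a_J$ on $\rH^*_c(\Omega_J,\cG')$ contributes to \eqref{eq:shapiro} for $\cG\otimes\cQ_T$ with eigenvalue $\alpha q^{k(r-j-k)}$.
\item $\dH(\cP_{T_1}\otimes\cQ_T)=0$ for every nonsingular $T_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $\cP_T$ and $\cQ_T$ are constant on $\Omega_J$, so (1) follows from \eqref{eq:shapiro}.

In (2), Witt's theorem gives $\rH_c^*(\Omega_J,\cG)=\ind_{P_J\cap H_x}^{P_J}\rH_c^*(\Omega_J,\cG')$. Passing to $N_J$-coinvariants integrates over $x+J^j$, which multiplies the eigenvalue by $q^{-kj}$. The stalk of $\cQ_T$ contributes $q^{-kr}$, and $\delta_J^{-1}$ contributes $q^{k(2r-k)}$.

For (3), take $j=r$ and $\alpha=1$.
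\end{proof}

\subsection{Test Functions}
Sections of $I_{2r}(0)$ live on the variety of Lagrangians in the doubled space $W^\square=W\oplus W^-$. The graphs of elements of $G$ form the open $G\times G$-orbit.

\begin{definition}
A function $\Phi\in\sS(V^{2r})$ is \emph{interior} if $f_\Phi$ is the $R_{2r}(V)$-component of a section supported in the open orbit.
\end{definition}

The zeta integral is nonzero on some section supported in the open orbit. By (D2), it is therefore nonzero on some interior $\Phi$.

\begin{proposition}\label{pr:interior}
An interior function has zero image under
\[
\sS(V^{2r})\to\omega\otimes\sS_T\to\omega\otimes\rH^0(Y,\cQ_T)\to\dH^0(\omega\otimes\cQ_T).
\]
\end{proposition}
\begin{proof}
By (D1), the image of $\Phi$ depends only on $f_\Phi$.

Suppose that $v$ splits. A partial Fourier transform identifies $\omega$ with $\sS(\Hom(V_\tau,K^n))$. It turns $\mathrm R_J$ into restriction to the maps that kill $J$. So functions supported on isomorphisms have zero image in $\rH^0(Y,\cQ_T)$. They form the regular representation of $G$, and on the open orbit $f_{\phi_1\otimes\ol\phi_2}$ is the matrix coefficient of $\phi_1,\phi_2$. These coefficients span $C_c^\infty(G)$, which proves the claim.

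Now let $E_v$ be a field. We may assume $r\ge2$, since otherwise $\cQ_T=0$.

\emph{Step 1: $\dH^0(Y_k,\omega\otimes\cQ_T)=0$ for $k\geq2$.} Let $\dim J=k$. Since $\dP(J)$ is connected, $\rH^0_c(\Omega_J,\dC)=0$. Stratify the contractible space $\dP(J)$ by the $\Omega_{J'}$ and use induction on $k$. This shows that $\rH_c^*(\Omega_J,\dC)$ has finite length, and that its constituents occur in the smooth functions on the flag variety of $\GL(J)$. The unnormalized Jacquet exponents of those are products of absolute values of positive roots.

In the mixed model, $\omega=\sS(\Hom(J,W))\otimes\sS(V_J^r)$, and $\GL(J)$ acts by $|\det|^r$ times its geometric action. Kudla's filtration \cite{Kud86} of $\omega_{N_J}$ is by the dimension $j$ of the kernel $J_0$ of a map $J\to W$ with totally isotropic image.

If $j>0$, the graded piece is induced from the stabilizer of $J_0$ in $\GL(J)$. Its unipotent radical acts trivially on the inducing module, and $\GL(J_0)$ acts by $|\det|^r$. Apply Shapiro's lemma once more, and consider the scalar $p\in\GL(J_0)$. It acts with eigenvalues
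\[
\alpha\, q^{-jr}q^{-jr}q^{j(2r-k)}q^{j(k-j)}=\alpha q^{-j^2},
\]
where $\alpha$ is a Jacquet exponent of $\rH_c^*(\Omega_J,\dC)$, so $|\alpha|\le1$. This piece does not contribute.

If $j=0$, then $\GL(J)$ acts freely and properly on the injective maps, so it has no higher homology. What remains is the homology of $\rU(V_J)$ on a family of spaces $C_c^\infty(V_J^{r-k}\times(V_J)^r_T)$. Stratify by the linear relations among the vectors, and localize in these relations and in the moment matrix. The fibres are single orbits, with stabilizers of the form $\rU(V'')\ltimes(\text{unipotent})$. Such groups are unimodular. They have no higher homology with trivial coefficients, as one sees from the building of $\rU(V'')$. So this piece contributes only in the degrees where $\rH_c^*(\Omega_J,\dC)$ is nonzero, and these are positive.

\emph{Step 2.} By Step 1, it suffices to show that the image of $\Phi$ in $\dH^0(Y_1,\omega\otimes\cQ_T)$ is zero. Let $J$ be an isotropic line. Use the mixed model $\sS(V^{2r})=\sS(W^\square)\otimes\sS(V_J^{2r})$. For a subspace $A\subset W^\square$ put
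\[
\mathscr R(A)=\big(\sS(A)\otimes\sS(V_J^{2r})\otimes\delta_J^{-1}\big)_{P_J}.
\]
Restriction to $A$, followed by integration over $P_J\backslash H$, gives a map $\rho_A\colon R_{2r}(V)\to\mathscr R(A)$. The Radon transform in the second variable is restriction to $W$. So it is enough to prove $\rho_W(\Phi)=0$.

The origin of $A$ does not contribute to $\mathscr R(A)$, since $a_J$ acts there by $q^{-1}$. Neither do anisotropic vectors, where the centre of $N_J$ acts by a nontrivial character. Thus $\mathscr R(W)$ is the space of sections of a sheaf on the set of isotropic lines $l\subset W$, with stalks $\mathscr R(l)=R_{2r-1}(V_J)$.

Extend $\rho_l$ to $I_{2r}(0)$, by zero on the other summand. It is equivariant for the pointwise stabilizer of $l$ in $\rU(W^\square)$, whose unipotent radical acts trivially on the target. Consider the sections that vanish on all Lagrangians containing $l$. They are compactly induced from a single orbit, and their coinvariants under this radical form $I_{2r-1}(-\frac12)$. By (D1), $\rho_l$ kills them. No graph contains $l$, so $\rho_l(\Phi)=0$.
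\end{proof}

\begin{lemma}\label{le:span}
The images of the regular functions generate $(\omega\otimes\sS_T)_H$ under $G$.
\end{lemma}
\begin{proof}
Fix $y\in V_T^r$. Then $(\omega\otimes\sS_T)_H=\omega_{H_y}=\sS(\langle y\rangle^r)\otimes R_r(y^\perp)$, with the diagonal action of $G$. The regular functions have image $\sS(\langle y\rangle^r)\otimes R'$ for a nonzero subspace $R'$. Its translate by $g$ is $\sS(\langle y\rangle^r)\otimes gR'$, and $R_r(y^\perp)$ is irreducible.
\end{proof}

\section{Unitary Shimura Varieties at a Bad Place}\label{s:geo}

Fix a place $u$ of $E$ above $v\in S$, of residue characteristic $p$. Put $K=E_u$, with completed algebraic closure $C$. In the first two subsections $V$ is a totally positive definite incoherent space of any rank $m$, so that the results also apply to the spaces $x^\perp$.

\subsection{Recollection on the Hodge--Tate Period Map}
Over $C$, the Hodge type Shimura variety of \cite{RSZ} is a disjoint union of copies of $X_L$. So $X_{L,C}$ carries polarized abelian schemes $A_0$ and $A$ with $E$-action, where $A_0$ is constant with complex multiplication. The level structure identifies $V(\dA^\infty)$ with the space of $E$-linear maps between their rational Tate modules. Let $\mathfrak X_L$ be the normalization in $X_{L,C}$ of the Siegel moduli scheme over $\cO_C$. Let $X^\circ_L\subset X_{L,K}^{\mathrm{an}}$ be the good reduction locus; it is everything when $X_L$ is proper.

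We use the following results. The Igusa stack is constructed at every prime in \cite[Theorem I]{DHKZ1} and \cite[Theorem I]{DHKZ2}, and its functoriality is \cite[Theorem B]{Kim}. For its fibres see \cite[\S4]{CS}, \cite{HK} and \cite[\S8.5]{DHKZ1}, applied to the datum of \cite{RSZ}.
\begin{enumerate}[(I1)]
\item For a suitable $\tau$ there is an $H(\dA^\infty)$-equivariant period map $\HT\colon\varprojlim X_L^\circ\to\dP(V_\tau)$. It is the base change of a map from the Igusa stack to $\mathrm{Bun}_H$ along $z\mapsto\cE_z$. Here $\cE_z$ is the modification of $V\otimes\cO$ on the Fargues--Fontaine curve that is enlarged along the line $z$. All this is compatible with morphisms of Shimura data.
\item On the Newton stratum of $b$, the complex $\mathrm R\pi_{\mathrm{HT}*}(O/\ell^i)$ is the one attached to the complex $\RG(\Ig^b,O/\ell^i)$ of smooth representations of $H_b(F_v)\times H(\dA^{\infty,v})$. At finite level the Igusa variety $\Ig^b$ is the perfection of a smooth variety over $\ol{\mathbb F}_p$. A power of its Frobenius is given by the value at $p$ of a multiple of the Newton cocharacter.
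\end{enumerate}

\begin{lemma}\label{le:strata}
Each $Y_k$ is a Newton stratum, and $Y\setminus Y^\iso$ is basic. If $b$ corresponds to $Y_k\supset\Omega_J$, then the eigenvalues of $a_J$ on $\rH^j(\Ig^b,\dQ_\ell)$ have absolute value at most $1$, and less than $1$ if $j>0$.
\end{lemma}
\begin{proof}
Put $J=J(z)$ and $k=\dim J$. Enlarging $V_\tau\otimes\cO$ along $z$ gives $\cE^+=\cO(1/k)\oplus\cO^{m-k}$, where $\cO(1/k)$ is the enlargement of $J\otimes\cO$. If $v$ splits, this is $\cE_z$. Otherwise $\cE_z$ is a hermitian subsheaf of $\cE^+$, and its only possible subbundle with positive slopes is $\cO(1/k)$. This lies in $\cE_z$ exactly when $J$ is totally isotropic. The first assertion follows.

On $Y_k$ we have $H_b(F_v)=D^\times\times\rU(V_J)$, with $D$ a division algebra, and $a_J$ acts through $p\in D^\times$. It replaces a lattice in the rational Tate module by its image under $a_J^{-1}$, which enlarges it along the part of largest slope. So by (I2), a positive power of $a_J$ acts on $\Ig^b$ as a positive power of Frobenius. On cohomology it acts by the inverse of pullback. Finally, $\rH^j$ of a smooth variety has weights at least $j$ \cite{Del}.
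\end{proof}

\begin{lemma}\label{le:basic}
Let $v$ be nonsplit and $b$ basic. Then $\Ig^b$ is a finite union of orbits $\rU(V')(F)\backslash\rU(V')(\dA^\infty)$, with $V'$ totally positive definite of rank $m$. Each such orbit for the Shimura variety of $y^\perp$ maps onto a translate of the adelic quotient of $\rU(y'^\perp)$, for a rational tuple $y'$ in some $V'$ with $T(y')=T(y)$.
\end{lemma}
\begin{proof}
At finite level $\Ig^b$ is a finite set. At one of its points, $A_0$ and $A$ are isoclinic of the same slope at each place of $E$ above $p$. So the ratios of their Frobenius eigenvalues are roots of unity. By Tate's theorem, $V'=\Hom_E(A_0,A)_\dQ$ has rank $m$, and $\rU(V')(\dA^\infty)=H_b(F_v)\times H(\dA^{\infty,v})$.

At infinite level the Hodge type variety embeds in the Siegel one. So a point of $\Ig^b$ is determined by its abelian varieties and their trivializations, and its stabilizer is $\rU(V')(F)$. On the Shimura variety of $y^\perp$, the tuple $y$ consists of homomorphisms $A_0\to A$, and these give $y'$.
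\end{proof}

\subsection{Cohomology of the Newton Strata}
We turn the cohomology of the tower into a complex on $Y$. On the \'etale site \cite{Ber93} of $X_L^\circ$, over $K$, take the Godement resolutions of $(O/\ell^i)(j)$ and their inverse limit over $i$. Push forward to the topological space $Y/L_v$, pull back to $Y$, and take the direct limit over all levels $L$. Tensoring with $\dC$ gives an $H(\dA^\infty)$-equivariant complex $\cF_V(j)$.

If $U\subset Y$ is an $L$-stable finite union of rational domains, its preimage $X_{L,U}\subset X^\circ_L$ is a compact analytic domain. So $\RG(X_{L,U},O(j))$ has finitely generated cohomology. For closed $Y'\subset Y$ we have
\begin{equation}\label{eq:germ}
\RG(Y',\cF_V(j))=\varinjlim_{L,U}\RG(X_{L,U},O(j))\otimes\dC,
\end{equation}
where $U$ runs over neighbourhoods of $Y'$.

\begin{proposition}\label{pr:strata}
Let $J$ be totally isotropic, and put $B=\rH^*_c(\Omega_J,\cF_V(j))$.
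\begin{enumerate}
\item $B$ is an admissible representation of $P_J\times H(\dA^{\infty,v})$, and $N_J$ acts trivially.
\item The eigenvalues of $a_J$ on $B$ have absolute value at most $1$.
\item If $\dim J=1$ and $m\geq2$, then $\SL_m(F_w)$ acts trivially on the generalized $1$-eigenspace of $a_J$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) By Lemma \ref{le:strata} and semicontinuity of Newton polygons, the preimage in $X^\circ_{L,C}$ of $Y\setminus(Y_1\cup\dots\cup Y_k)$ is the tube of a closed subscheme of the special fibre of $\mathfrak X_L$. By Huber's theorem \cite[\S3]{Hub}, the compactly supported cohomology of such a tube with coefficients in $O$, defined as a direct limit over compact supports, is finitely generated. The same then holds over $K$. So $\rH_c^*(Y_k,\cF_V(j))=\ind_{P_J}^{H(F_v)}B$ is admissible, even with coefficients in $O$. Hence so is $B$.

The rest is Boyer's argument \cite{Boy}. Fix the level away from $v$. Let $P_0\subset P_J$ be a small compact open subgroup with $a_JP_0a_J^{-1}\subset P_0$. Then $B^{P_0}\subset a_JB^{P_0}$, with equality by dimension. So $B^{P_0}$ is fixed by all the groups $a_J^{-i}P_0a_J^i$, whose union contains $N_J$.

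(2) Let $M$ be the complex of $O$-modules computing $B$ at a fixed pro-$p$ level at $v$ and a fixed level elsewhere. The idempotents $\varepsilon_d$ of the principal congruence subgroups of $D^\times$ act on $M$ by (I2). Every class of $M/\ell$ is fixed by some $\varepsilon_d$. The cohomology of $M$ is finitely generated, so $M=\varepsilon_dM$ for large $d$ by Nakayama's lemma. Thus $M$ is computed from $\Ig^b$ at one finite level. A polynomial in $a_J$ that kills the cohomology at that level is nilpotent on $M$. Now apply Lemma \ref{le:strata}.

(3) Here $\Omega_J$ is a point, and $B$ is the Galois cohomology of $\RG(\Ig^b)(j)$. By Lemma \ref{le:strata}, only $\rH^0(\Ig^b)$ contributes to the eigenspace. Call the open stratum of the special fibre of $\mathfrak X_L$ corresponding to $Y_1$ the ordinary locus. By normality it has the same connected components as its tube. We must show that $\SL_m(F_w)$ fixes these components in the tower at $w$. We adapt an argument of Chai \cite{Cha}.

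The stabilizer $\Gamma\subset\GL_m(F_w)$ of an irreducible component in this tower is cocompact, because there are finitely many components at each level. Its intersection with $L_w$ is a geometric monodromy group, so its Lie algebra $\mathfrak g$ is semisimple \cite{Del}. The normalizer of $\mathfrak g$ is algebraic and cocompact, hence contains a Borel subgroup. Therefore $\mathfrak g=\mathfrak{sl}_m$ or $\mathfrak g=0$. In the first case $\Gamma\cap\SL_m(F_w)$ is open. It is not compact, since its normalizer is cocompact. So it is all of $\SL_m(F_w)$.

It remains to exclude a connected component on all of whose irreducible components $\mathfrak g=0$. On the closure of each of them, the Frobenius eigenvalues of $A$ are powers of fixed numbers up to roots of unity. So the Newton polygon is constant there. The connected component is then open and closed in the special fibre, and its tube is a component of $X^\circ_{L,C}$. A component of the infinite tower above it maps into the profinite set $Y_1$, hence to a point. But such a component is stable under $\mathrm{SU}(V_v)$ by strong approximation (and by Section \ref{ss:cuspfin} if $F=\dQ$). This group fixes no point of $Y_1$, a contradiction.
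\end{proof}

\subsection{Cohomology Vanishing Lemma}
We return to the space $V$ attached to $\pi$.

\begin{lemma}\label{le:vanish}
For every level $L$, we have $\rH^i(\ol X_{L,\ol E},\ol\dQ_\ell)_\fm=0$ for $i\neq n-1$, and $\RG(\ol X_{L,E_u},\ol\dQ_\ell(r))_\fm=0$ for every finite $u\nmid\ell$.
\end{lemma}
\begin{proof}
By Lemma \ref{le:boundary} we may replace $\ol X_L$ by $X_L$. Let $\rho'$ be an irreducible Galois constituent of $\rH^i(X_{L,\ol E},\ol\dQ_\ell)_\fm$. At almost all totally split primes, the Hecke polynomial kills Frobenius \cite[\S1.4]{DHKZ2}. Modulo $\fm$, it is the characteristic polynomial of Frobenius in the Galois representation $\rho$ of weight $n-1$ attached to $\Pi$ or to its conjugate. So on an open subgroup of the Galois group, the characteristic polynomial of $\rho(g)$ kills $\rho'(g)$.

This relation persists on the Zariski closure of the image of that subgroup under $\rho\oplus\rho'$, which is reductive. The kernel of $\rho$ on this group is unipotent, hence trivial. So over a finite extension, $\rho'$ is a summand of a sum of tensor products of $\rho$ and $\rho^\vee$. The relation also shows that $\rho'$ has weight $n-1$, so $i=n-1$.

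By \cite{Car}, the Weil--Deligne representation of $\rho$ at $u$ is pure. Purity passes to tensor products, duals and summands, and is insensitive to finite extensions \cite[\S1]{TY}. So $\rho'(r)$ and its Tate dual are pure of weight $-1$ at $u$, and have no invariants. Local duality and the Euler characteristic formula give $\RG(E_u,\rho'(r))=0$.
\end{proof}

This holds for every choice of isomorphism in (G2). Hence $\fm$-primary Chow classes are homologically trivial, and their heights are defined.

\section{Local Indices}\label{s:index}

Write $x\in V^r$ as $(x_1,x')$ with $x'\in V^{r-1}$. Let $\Jac\subset G$ be the Jacobi group. It is generated by the Siegel unipotent radical, the substitutions $x_1\mapsto x_1+x'c$, and the group $\rU(1,1)$ acting on the variable $x_1$.

\begin{definition}
A family of linear forms $c(T_1;\cdot)$ on $\sS$, indexed by $T_1\in\Herm_r^+$, is \emph{Jacobi modular} if
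\begin{enumerate}
\item $c(T_1;\phi(\cdot\,a))=c(T_1[a];\phi)$ for $a\in\GL_r(E)$, where $T(xa)=T(x)[a]$;
\item for $T'\in\Herm^+_{r-1}$ and $\phi\in\sS$, the sum of $c(T_1;\omega(g^\infty)\phi)\,\mathbf q^{T_1}(g_\infty)$ over the $T_1$ with lower right block $T'$ converges to a smooth function on $\Jac(F)\backslash\Jac(\dA)$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pr:index}
Let $u$ lie above $v\in S$. For $T_1,T_2\in\Herm_r^+$ there are $H(F_S)$-invariant linear forms $\beta_u(T_1,T_2;\Phi)$ in $\Phi\in\sS\otimes\ol\sS$, depending only on the restriction of $\Phi$ to $V^r_{T_1}\times V^r_{T_2}$, with the following properties.
\begin{enumerate}
\item Let $\phi_{1v}\otimes\ol\phi_{2v}$ be regular, and let $L$ fix both factors. There is an ideal $\fa$ of finite codimension, depending only on these data, such that
\[
\beta_u(T_1,T_2;\phi_1\otimes\ol\phi_2)=\vol^\natural(L)\langle e_1Z_{T_1}(\phi_1),e_2Z_{T_2}(\phi_2)\rangle_u
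\]
for all $T_1,T_2$, all $L$-invariant $\phi_i=\phi_{iv}\otimes\phi_i^v$, and all projectors $e_i$ modulo $\fa$.
\item For fixed $T_2$ and $\phi_2$, the family $\beta_u(T_1,T_2;\,\cdot\otimes\ol\phi_2)$ is Jacobi modular.
\item $\beta_u(T_1,T_2;\Phi_v\otimes\Phi^v)=0$ if $\Phi_v$ is interior.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\bH=H(F_S)$ and $\cF=\cF_V(r)^{L^S}$, a complex of $\dT$-modules. By Lemma \ref{le:vanish} and the comparison theorem \cite{Ber93},
\begin{equation}\label{eq:acyclic}
\RG(Y,\cF_\fm)=0 .
\end{equation}
When $F=\dQ$, Section \ref{ss:cuspfin} shows that $\cF_\fm$ is unchanged if $X_L^\circ$ is replaced by $\ol X_L$. We use that version whenever we take traces over special cycles. We tensor the local objects $\sS_T,\cP_T,\cQ_T$ with $C_c^\infty(V^r_T(\dA^{\infty,v}))^{L^S}$ and keep their names. Fix $T_2$, and put $\cP=\cP_{T_2}$ and $\cQ=\cQ_{T_2}$.

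\emph{Step 1: the trace.} By Shapiro's lemma, $\dH(\cF\otimes\cP)$ is a direct sum of complexes
\[
\RG(\dP(y^\perp),\cF)\otimes^{\mathrm L}_{H_y(F_S)}\dC,
\]
one for each $\bH L^S$-orbit of $y\in V^r_{T_2}(\dA^\infty)$. The Shimura variety $X_y$ of $y^\perp$ has dimension $r-1$ and maps to $\dP(y^\perp)$. Restrict to $X_y$ and apply the geometric trace, weighted by the volume of the level. Then project $\RG(K,\dQ_\ell(1))$ to $\rH^1(K,\dQ_\ell(1))[-1]$. This gives a linear form
\[
t\colon\dH^{2r-1}(\cF\otimes\cP)\to\dC .
\]
For a class $\gamma$ of level $L$ defined near the support of the section $\phi$ of $\cP$, the value $t(\gamma\otimes\phi)$ is $\vol^\natural(L)$ times the trace of $\gamma$ over $Z_{T_2}(\phi)$.

By \eqref{eq:germ}, a class in the source of $t$ involves only finitely many complexes $\RG(X_{L,U},O(r))$. So the source is a union of finite-dimensional $\dT$-modules. Its localization $\dH^{2r-1}(\cF_\fm\otimes\cP)$ is therefore a direct summand, and we restrict $t$ to it.

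\emph{Step 2: $t$ kills the image of $\dH^{2r-1}(Y\setminus Y^\iso,\cF_\fm\otimes\cP)$.} We may assume that $v$ is nonsplit. Let $b$ be basic and put $\cA=C^\infty(\Ig^b,O)^{L^S}$. By (I2), on $Y\setminus Y^\iso$ the complex $\cF$ is built from the \'etale sheaves attached to $\cA/\ell^i$. Write $\cF[\cB]$ for the same construction applied to a subrepresentation $\cB\subset\cA$.

Let $\varepsilon_d$ be the projector onto depth at most $d$ for $H_b(F_v)$; it is defined over $\mathbb Z[1/p]$ \cite[Appendix A]{Dat}. Let $\cB_d$ be the part of $\varepsilon_d\cA$ killed by $\fm$. At a fixed level away from $v$, $\varepsilon_d\cA$ is generated by a module of finite rank on which the Hecke action is semisimple. So some Hecke operator outside $\fm$ maps it into $\cB_d$. Also, for $U\subset Y\setminus Y^\iso$, Nakayama's lemma shows that $\varepsilon_d=1$ on $\RG(X_{L,U},O(r))$ for large $d$. Hence $\cF_\fm=\varinjlim_d\cF[\cB_d]$ on $Y\setminus Y^\iso$.

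It now suffices to show, for each $i$, that the geometric trace vanishes on the compactly supported cohomology complex of $(\dP(y^\perp)\setminus Y^\iso)_C$ with coefficients in the sheaf attached to $\cB_d/\ell^i$. That complex lies in degrees at most $2r-2$. So the trace, as a morphism in the equivariant derived category, is determined by its effect in degree $2r-2$.

Let $\cA_y$ be the analogue of $\cA$ for $X_y$. By Poincar\'e duality \cite[Theorem 7.3.1]{Ber93}, the trace on $X_y$ corresponds to a map from the sheaf attached to $\cA_y/\ell^i$ to the constant sheaf. At a geometric point, these maps give a linear form $\cA_y\to O$. Almost all spherical Hecke operators of $H_y$ multiply it by their degree. By Lemma \ref{le:basic} and weak approximation, it is a combination of the invariant integrals over the orbits. These vanish on the restriction of $\cB_d$, by Lemmas \ref{le:basic} and \ref{le:period}(2). This proves the claim.

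By Step 2, Proposition \ref{pr:strata}(1) and Lemma \ref{le:exp}(1), $t$ factors through a linear form
\[
\tilde t\colon\dH^{2r-1}(\cF_\fm\otimes\cQ)\to\dC .
\]
It need not be unique; we fix one choice.

\emph{Step 3: construction of $\beta_u$.} Let $c\colon\cC\to\cF_\fm[2r]$ be a morphism of equivariant complexes, and suppose that
\begin{equation}\label{eq:negl}
\dH(\cC\otimes\cQ)=0 .
\end{equation}
Regard $\Gamma=\RG(Y,\cC)$ as a constant complex, and form a triangle $\cC'\to\Gamma\to\cC$. By \eqref{eq:acyclic}, $\mathrm{RHom}(\Gamma,\cF_\fm)=0$. So $c[-1]$ extends uniquely along $\cC[-1]\to\cC'$ to a morphism $\cC'\to\cF_\fm[2r-1]$. Let $\beta_\cC$ be the composite
\[
\rH^0(Y,\cC)\otimes\sS_{T_2}\to\dH^0(\Gamma\otimes\cQ)\xleftarrow{\ \sim\ }\dH^0(\cC'\otimes\cQ)\to\dH^{2r-1}(\cF_\fm\otimes\cQ)\xrightarrow{\ \tilde t\ }\dC .
\]
By the uniqueness, $\beta_\cC$ is compatible with morphisms between such pairs $(\cC,c)$.

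For $T\in\Herm_j^+$ with $j\le r$, and $x\in V_T^j$, put
\[
\cF_T=\Big(\ind_{H_x(\dA^\infty)}^{H(\dA^\infty)}\cF_{x^\perp}(r-j)\Big)^{L^S}[-2j].
\]
The maps between the Shimura varieties are finite and unramified, and their formation commutes with change of level. So if $T'$ is the lower right block of $T_1$, purity gives equivariant Gysin morphisms $\cF_{T_1}\to\cF_{T'}\to\cF$. Constant functions give $\cP_{T_1}\to\cF_{T_1}[2r]$. We obtain
\begin{equation}\label{eq:gysin}
\cP_{T_1}\to(\cF_{T'})_\fm[2r]\to\cF_\fm[2r].
\end{equation}
The composite sends a section $\phi$ to the class of $Z_{T_1}(\phi)$, with supports in the support of that section.

The sheaf $\cP_{T_1}$ satisfies \eqref{eq:negl} by Lemma \ref{le:exp}(3). We define $\beta_u(T_1,T_2;\cdot)=\beta_{\cP_{T_1}}$, with the universal sign of (G8). It factors through $\dH^0(\sS_{T_1}\otimes\cQ)$. So it is $\bH$-invariant, and (3) follows from Proposition \ref{pr:interior}.

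\emph{Step 4: proof of (1).} Let $C_i$ be the union of the $\dP(x^\perp)$ for $x\in\supp\phi_{iv}$. These sets are compact and $L$-stable, and they are disjoint by regularity. Choose a neighbourhood $U$ of $C_2$ as in \eqref{eq:germ} that misses $C_1$.

Over $Y\setminus C_1$, the function $\phi_1$ is a section of $\cC'=\ker(\sS_{T_1}\to\cP_{T_1})$. By construction, its image $\gamma\in\rH^{2r-1}(Y\setminus C_1,\cF_\fm)$ is the unique class whose coboundary is the class of $Z_{T_1}(\phi_1)$. Moreover $\phi_1\otimes\ol\phi_2$ is a global section of $\cC'\otimes\cP$. So $\beta_u(T_1,T_2;\phi_1\otimes\ol\phi_2)=\pm t(\gamma\otimes\ol\phi_2)$.

Choose $\fa$ stable under the adjoint $e\mapsto e^*$ and killing the cohomology of $\ol X_{L,K}$ and of $X_{L,U}$. Let $\gamma_1$ be a class on the complement of $e_1Z_{T_1}(\phi_1)$ as in (G8). The restriction of $e_2^*\gamma_1$ to $X_{L,U}$ is $\fm$-primary and represents $\gamma$. Its trace over $Z_{T_2}(\ol\phi_2)$ is the local index in (1).

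\emph{Step 5: proof of (2).} The condition for $\GL_r(E)$ holds because $x\mapsto xa$ identifies the composites \eqref{eq:gysin} for $T_1$ and $T_1[a]$.

Fix $T'$ and $x'\in V^{r-1}_{T'}$, and put $\cC=(\cF_{T'})_\fm[2r]$. We claim that $\cC$ satisfies \eqref{eq:negl}. Apply Proposition \ref{pr:strata} to $x'^\perp$, and Lemma \ref{le:exp}(2) with $j=r-1$. The eigenvalues of $a_J$ on the stratum $Y_k$ are $\alpha q^{-k(k-1)}$ with $|\alpha|\le1$. So only $k=1$ and $\alpha=1$ can contribute. By Proposition \ref{pr:strata}(3), this part is induced at $w$ from a representation filtered by characters. By Lemma \ref{le:hecke}, it vanishes after localization at $\fm$. This proves the claim.

By \eqref{eq:gysin}, the single form $\beta_\cC$ computes $\beta_u(T_1,T_2;\cdot)$ for all $T_1$ with block $T'$. The image of $\phi_1$ in $\rH^0(Y,\cC)$ is the class of $Z_{T_1}(\phi_1)$, viewed as a divisor on the union of the Shimura varieties of $x'^\perp$.

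We finish with W.~Zhang's reduction to divisors \cite{Zha}. Decompose $x_1$ along $\langle x'\rangle\oplus x'^\perp$. The generating series of these divisors, over all $T_1\geq0$ with block $T'$, is then a finite sum of products of a theta series of $\langle x'\rangle$ with a generating series of special divisors for $x'^\perp$. By \cite[Theorem 3.5]{Liu1} or \cite{Raum}, it is an automorphic function on $\Jac(\dA)$ with values in the Picard group. The terms with $T_1$ singular are multiples of the Hodge class. The group $H_{x'}(\dA^\infty)$ fixes this class, so these terms vanish in $\rH^0(Y,\cC)$ by Lemma \ref{le:hecke}. Applying $\beta_\cC$ gives (2).
\end{proof}

\section{The Arithmetic Inner Product Formula}\label{s:aipf}

\subsection{Preparation}
For $\Phi\in\sS\otimes\ol\sS$, let $E(s,(g_1,g_2),\Phi)$ be the Siegel Eisenstein series on $\rU(W^\square)$, restricted to $G\times G$. It is formed with a holomorphic section whose value at $s=0$ is the Siegel--Weil section of $\Phi$ times the Gaussian. Let $\pr$ be the orthogonal projection to $\cM_\pi$ in the variable $g_1$.

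By the doubling identity and Lemma \ref{le:period}(1), $\pr$ kills the value at $s=0$ of the Eisenstein series of any holomorphic section. So $\pr E'(0,\cdot,\Phi)$ does not depend on the choice of section, and it lies in $\cM_\pi\otimes\ol\cM_\pi$. Put
\[
\Delta(\phi_1\otimes\ol\phi_2)(g_1,g_2)=\langle Z^\fm_{\phi_1}(g_1),Z^\fm_{\phi_2}(g_2)\rangle^\natural-\pr E'(0,(g_1,g_2),\phi_1\otimes\ol\phi_2).
\]
The map $\Delta\colon\sS\otimes\ol\sS\to\cM_\pi\otimes\ol\cM_\pi$ is $G(\dA^\infty)^2$-equivariant and $H(F_S)$-invariant. Let $\Delta(T_1,T_2;\Phi)$ be the coefficient of $\mathbf q^{T_1}\ol{\mathbf q^{T_2}}$ in the restriction of $\Delta(\Phi)$ to $G(F_\infty)^2$. It depends only on the restriction of $\Phi$ to $V^r_{T_1}\times V^r_{T_2}$, and it is Jacobi modular in the first variable.

\begin{proposition}\label{pr:regular}
If $\Phi=\bigotimes_{v\in S}\Phi_v\otimes\Phi^S$ with every $\Phi_v$ regular, then
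\begin{equation}\label{eq:key}
\Delta(T_1,T_2;\Phi)=\sum_{u\mid S}\log q_u\cdot\beta_u(T_1,T_2;\Phi).
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $\Phi_v=\phi_{1v}\otimes\ol\phi_{2v}$, and that $T(x)$ is nonsingular on the support of each $\phi_{iv}$. Take $\phi_i^S=1_{\Lambda^r}$ and let $g_1,g_2$ range over $G(\dA^S)$; this accounts for all $\Phi^S$. Fix a level $L$.

Let $e$ be a projector modulo a sufficiently small ideal. Then Proposition \ref{pr:index}(1) applies for all $u\mid S$, we have $eZ_{\phi_i}=Z^\fm_{\phi_i}$, and $e$ acts as $\pr$ on holomorphic forms of the levels that occur below. We may take $e$ divisible by $\hs$, and a square of such an element. Write $Z_i$ for the $T_i$-th term of $eZ_{\phi_i}(g_i)$. Terms with singular $T_i$ vanish.

For $v\in S$, the restriction of $f_{\Phi_v}$ to the big Bruhat cell is the Fourier transform of the pushforward of $\Phi_v$ under the moment map. By regularity, this pushforward is smooth and compactly supported. So $f_{\Phi_v}$ is supported in the big cell. Extend it to a section that is independent of $s$ in the unipotent coordinate of that cell. Its $T$-th Whittaker coefficient at $1$ then vanishes for all $s$, unless $T$ is nonsingular and represented by $V_v$.

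Hence the $(T_1,T_2)$-th Fourier coefficient of $E'(0,(g_1,g_2),e\phi_1\otimes\ol{e\phi_2})$ is $\sum_u\fE_{T_1,T_2,u}$, where $u$ runs over the archimedean places and the inert places not above $S$. Here, as in \cite[\S3]{LL1}, $\fE_{T_1,T_2,u}$ collects the nonsingular $T$ with diagonal blocks $T_1,T_2$ that $V$ fails to represent exactly at $u$.

Let $u$ be finite and not above $S$. Then $\vol^\natural(L)\log q_u\langle Z_1,Z_2\rangle_u$ is zero if $u$ is split, and equals $\fE_{T_1,T_2,u}$ if $u$ is inert. This is \cite[Propositions 7.1 and 8.1]{LL1}, which rests on \cite{LZ}. At such places the proofs use only that all data above the residue characteristic are unramified, that the test functions are regular at two other places, and that the cycles are cohomologically trivial. For $F=\dQ$ see Section \ref{ss:cuspfin}.

Let $u$ be archimedean. Let $\kappa(g_1)$ be the Kudla--Millson theta series of $e\phi_1$ for the $u$-nearby space, and let $\kappa_1$ be its $T_1$-th coefficient. Let $\xi_i$ be the Green form for $Z_i$ from \cite{GS}, so that $dd^c\xi_1+\delta_{Z_1}=\kappa_1$. It is defined for nonsingular $T_1$ of any signature. We conjugate all objects with index $2$ without further mention. The archimedean arithmetic Siegel--Weil formula (\cite[Theorem 4.20]{Liu1}, \cite{GS}), normalized as in \cite[\S10]{LL1}, says that
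\[
\fE_{T_1,T_2,u}=\vol^\natural(L)\Big(\int_{Z_2}\xi_1+\int\kappa_1\wedge\xi_2\Big).
\]
Let $\gamma_2$ be a Green form with $dd^c\gamma_2+\delta_{Z_2}=0$. The contribution of $u$ to the height is
\begin{equation}\label{eq:stokes}
\int_{Z_1}\gamma_2=\int_{Z_2}\xi_1+\int\kappa_1\wedge\gamma_2 .
\end{equation}
So $\fE_{T_1,T_2,u}$ exceeds the normalized contribution by the $T_1$-th coefficient of
\[
c_u(g_1)=\vol^\natural(L)\int\kappa(g_1)\wedge(\xi_2-\gamma_2).
\]
This is a smooth automorphic function of moderate growth. We have $\pr c_u=0$, because the archimedean component of $\pi$ lifts to $\rU(n)$ and therefore not to $\rU(n-1,1)$ \cite{Paul}. For $F=\dQ$ see Section \ref{ss:cuspinf}.

Fix $T_2$ and $g_2$, and let a subscript $T_2$ denote the Fourier coefficient in the second variable. Consider the automorphic function
\[
g_1\longmapsto\langle Z^\fm_{\phi_1}(g_1),Z_2\rangle^\natural-E'(0,(g_1,g_2),e\phi_1\otimes\ol{e\phi_2})_{T_2}+\sum_{u\mid\infty}c_u(g_1).
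\]
We have shown that on $G(\dA^S)$ its Fourier expansion is
\[
\sum_{T_1\in\Herm_r^+}\ \sum_{u\mid S}\vol^\natural(L)\log q_u\,\langle Z_1,Z_2\rangle_u .
\]
By weak approximation it is therefore a holomorphic form, and its level does not depend on $e$. Apply $\pr$. On one hand we obtain $\Delta(\phi_1\otimes\ol\phi_2)_{T_2}$. On the other hand $\pr$ acts as the Hecke operator corresponding to $e$, which replaces $Z_1$ by $eZ_1$ in the expansion. Proposition \ref{pr:index}(1) now gives \eqref{eq:key}.
\end{proof}

\begin{proposition}\label{pr:all}
The identity \eqref{eq:key} holds for every $\Phi\in\sS\otimes\ol\sS$.
\end{proposition}
\begin{proof}
Fix $T_2$. Let $\mathscr N\subset\bigotimes_{v\in S}(\omega_v\otimes\sS_{T_2,v})_{H(F_v)}$ be the space of $\Phi_S$ such that \eqref{eq:key} holds for $\Phi_S\otimes\Phi^S$, for all $T_1$ and all $\Phi^S$. The difference of the two sides of \eqref{eq:key} is Jacobi modular, by Proposition \ref{pr:index}(2).

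For $\Phi_S\in\mathscr N$, each of the resulting automorphic functions on $\Jac(\dA)$ vanishes on $\Jac(\dA^S)$. By weak approximation it vanishes identically. So $\mathscr N$ is stable under $\Jac(F_S)$. It is also stable under $\GL_r(E)$, and hence under its closure $\GL_r(E\otimes_FF_S)$. These two groups generate $G(F_S)$.

By Proposition \ref{pr:regular}, $\mathscr N$ contains the regular functions. By Lemma \ref{le:span}, it is the whole space.
\end{proof}

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:aipf}]
Let the test vectors vary at $S$ and keep them fixed elsewhere. By the doubling identity \cite[\S3]{LL1}, the difference of the two sides of \eqref{eq:aipf} is
\[
\iint\ol{f_1(g_1)}f_2(g_2)\,\Delta(\phi_1\otimes\ol\phi_2)(g_1,g_2)\,dg_1\,dg_2 .
\]
By equivariance and (D2), it equals $c\prod_{v\in S}\mathfrak Z^\natural_{\pi_v,V_v}$ for a constant $c$.

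For each $v\in S$, choose $f_{1v},f_{2v}$ and an interior $\Phi_v$ with $\mathfrak Z^\natural_{\pi_v,V_v}(\ol f_{1v},f_{2v},\Phi_v)\neq0$. By Propositions \ref{pr:all} and \ref{pr:index}(3), we have $\Delta(T_1,T_2;\Phi_S\otimes\Phi^S)=0$ for all $T_1,T_2$ and $\Phi^S$. So the cusp form $\Delta(\Phi_S\otimes1_{\Lambda^{2r}})$ vanishes on $G(\dA^S)^2$, and hence everywhere. Thus $c=0$, which proves Theorem \ref{thm:aipf}.

The map $\ol f\otimes\phi\mapsto\Theta_\phi(f)$ is $H(\dA^\infty)$-equivariant and factors through $\sigma$, by (D2). Its values are homologically trivial by Lemma \ref{le:vanish}. If $L'(\frac12,\pi)\ne0$, it is nonzero by \eqref{eq:aipf}. This proves Theorem \ref{thm:main}.
\end{proof}

\appendix
\section{The Cusps}\label{s:cusp}

Let $F=\dQ$. A cusp of $X_L$ is given by an isotropic line $I$ in the nearby space of signature $(n-1,1)$. The boundary component of $\ol X_L$ above it is geometrically an abelian variety. We say that $\phi_i$ \emph{meets} the cusp if, in the level structure there, $I_v$ is orthogonal to some $x\in\supp\phi_{iv}$ for each $v\in S$. If $\phi_{1v}\otimes\ol\phi_{2v}$ is regular, no cusp is met by both $\phi_1$ and $\phi_2$.

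\subsection{Boundary Classes}
\begin{lemma}\label{le:boundary}
Some element of $\dT\setminus\fm$ kills both the kernel of $\CH^r(\ol X_L)_\dC\to\CH^r(X_L)_\dC$ and the cohomology of $\ol X_L$ with supports in the boundary.
\end{lemma}
\begin{proof}
In the limit over levels, the Chow groups and the cohomology of the boundary are induced from the stabilizer of $I$. Its unipotent radical acts through translations by torsion points, hence trivially.

Let $p'$ be a split prime that is congruent to $1$ modulo a sufficiently divisible integer. On the vectors relevant to level $L$, the element $\mathrm{diag}(p',1,\dots,1,p'^{-1})$ at $p'$ acts as the inverse of the corresponding rational element. That element induces multiplication by $p'^{\pm1}$ on the abelian variety. So its eigenvalues are integral powers of $p'$ with bounded exponents; for Chow groups this is \cite{Bea}. Ramification along the boundary and the modulus character only shift the exponents.

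Hence, for large $N$, the operator $\prod_{|c|\le N}\prod_{i\ne j}(\alpha_i/\alpha_j-p'^c)$ at $p'$ kills both spaces. It lies outside $\fm$ if the Satake parameters of the tempered representation $\pi_{p'}$ are distinct. The Galois representation of $\Pi$ has distinct Hodge--Tate weights. So by Sen's theorem, the image of every open subgroup contains regular semisimple elements. Chebotarev's theorem provides $p'$.
\end{proof}

\subsection{Finite Places}\label{ss:cuspfin}
Let $u\mid S$. By \cite{LS}, $X_L^\circ$ and $X_L$ have the same cohomology, in particular the same geometric components. The period map extends to the compactification \cite[Theorem 4.1.1]{Sch}. Off the good reduction locus, $A$ degenerates to an extension of an abelian variety of definite signature by a torus of rank one over $E$. So the Hodge--Tate line is the rational line given by the torus, and this locus maps to $Y_1$.

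Let $\ol\cF$ be the analogue of $\cF$ for $\ol X_L$. The cone of $\ol\cF_\fm\to\cF_\fm$ is supported on the profinite set $Y_1$. It has no global cohomology, by Lemma \ref{le:boundary}. So it is zero, as used in Section \ref{s:index}.

Now let $u\nmid S$. The proofs of \cite[Propositions 7.1 and 8.1]{LL1} use properness in order to express the local index as an intersection number on a smooth proper model. We use the smooth toroidal model \cite{Lan}, and extend the integral cycles by taking closures. Suppose that the closure of an integral special cycle meets a boundary component. Its homomorphisms $A_0\to A$ extend to the semi-abelian degeneration, so on Tate modules they land in $I^\perp$. Thus $\phi_i$ meets that cusp. The two closures are therefore disjoint near the boundary, and the intersection number is the one computed in \cite{LL1}.

\subsection{The Archimedean Place}\label{ss:cuspinf}
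Let $\epsilon$ generate $I$. Near the cusp, represent a negative line by $z$ with $(z,\epsilon)=1$, and put $h=-(z,z)$, which tends to infinity. Norms are taken in the invariant metric, and means are taken over the level sets of $h$. The region $R\le h\le2R$ has volume $O(R^{1-2r})$. A smooth $j$-form on $\ol X_L$ has norm $O(h^{j/2})$.

Construct $\gamma_2$ with the Green operator of a K\"ahler metric on $\ol X_L$. It is smooth away from $Z_2$. The usual bound for the Green kernel shows that its mean norm grows at most polynomially in $h$.

The Radon transform along $I_w$ takes values in a representation induced from $\GL_1\times\GL_{n-2}\times\GL_1$, with normalized characters $|\cdot|^{\pm1/2}$ on the outer factors. So it is killed by $\hs$. Since $\hs$ divides $e$,
\begin{equation}\label{eq:meanzero}
\int_{I^r(\dA^\infty)}\omega(g)e\phi_i(x+x_0)\,dx_0=0\qquad\big(x\in(I^\perp)^r,\ g\in G(\dA^\infty)\big).
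\end{equation}
Poisson summation along $I^r$ then shows that $\kappa(g_1)$ decreases rapidly in $h$, with moderate growth in $g_1$.

By \cite{GS}, $\xi_i$ is a weighted sum, over lattice points $x$ with $T(x)=T_i$, of forms $\int_1^\infty\nu(\sqrt t\,x)\,dt/t$. The coefficients of $\nu(x)$ are polynomials in $x$ of degree at most $2r-2$, times a Gaussian in $(x,z)/\sqrt h$. The terms with $x\notin(I^\perp)^r$ contribute $O(\exp(-ch))$, for some $c>0$, to $\xi_i$, to $\kappa_1$, and to their derivatives. If $\phi_i$ does not meet the cusp, there are no other terms.

The other terms lie in finitely many cosets of a lattice of rank $2r$ in $I^r$. On each coset the weights are periodic, with mean zero by \eqref{eq:meanzero}. For fixed $t$, the Gaussian has width $\sqrt{h/t}$ on this lattice. So the sum of the norms of the terms has mean $O(t^{r-1}(h/t)^r)$. For $t\le h$, Poisson summation improves this bound for the sum itself by a factor $\exp(-ch/t)$. Integrating over $t$, we find that the sum of the norms of the terms of $\xi_i$ has mean $O(h^r)$, and that $\xi_i$ has mean norm $O(h^{r-1})$.

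At each cusp, the objects of one index are exponentially small and those of the other have polynomial growth. So the star product converges absolutely term by term, and it unfolds to the local archimedean identity exactly as in the compact case. The rapid decrease of $\kappa$ shows that $c_u$ converges, has moderate growth, and may be projected under the integral sign.

It remains to prove \eqref{eq:stokes}. Apply Stokes' theorem with a smooth cutoff in $h/R$, whose first two derivatives are bounded. At a cusp not met by $\phi_1$, the error is exponentially small. At any other cusp $\gamma_2$ is smooth on $\ol X_L$, so $\gamma_2$, $d\gamma_2$ and $d^c\gamma_2$ have norm $O(h^{r-1/2})$. The error there is
\[
O\big(R^{1-2r}\cdot R^{r-1}\cdot R^{r-1/2}\big)=O(R^{-1/2}),
\]
which tends to zero.

\end{document}
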